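\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Es}{\widehat{\mathbb{E}}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\fin}{\hfill$\square$\medskip}
\usepackage{theorem}
\theorembodyfont{\upshape}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Scaling limits for Brownian motion and its Wiener sausage among moving Poissonian obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian motion conditioned to survive up to time $t$ among Poissonian soft obstacles that themselves diffuse, and identify the annealed scaling limit of the path in every dimension $d\ge3$. For $d=3$ the scale is $t^{1/4}$ and the limit is a fractional Gaussian process of index $1/4$. For $d=4$ the scale is $\sqrt{t/\log t}$ and the limit is a Brownian motion. Both results hold for almost every intensity, with constants given by the derivative of the survival rate. For $d\ge5$ the usual invariance principle holds at every intensity. No parameter is assumed to be small. We also show that for $d=3$ the Wiener sausage fills the range of the limit process, so that its volume divided by $t^{3/4}$ has a random limit.
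\end{abstract}

\section{Introduction}
The path of a Brownian particle conditioned to survive among immobile random obstacles is by now well understood. In this article the obstacles move, and we determine the scaling limit of the surviving path in dimensions $d\ge3$.

Here is the model. Fix $\nu,\kappa>0$ and a bounded, radial, radially nonincreasing function $W\ge0$ on $\R^d$, supported in $\overline B(0,a)$, with $\int W>0$. Let $\n$ be the law of a Brownian motion $Y$ with transition density
\[
p_s(x)=c_0s^{-d/2}e^{-|x|^2/2\kappa s},\qquad c_0=(2\pi\kappa)^{-d/2},
\]
started from Lebesgue measure. The obstacles form a Poisson process $(Y^i)$ of paths with intensity $\nu\n$ and law $\p_\nu$, and they kill at rate $V(s,x)=\sum_iW(x-Y^i_s)$. The particle is an independent standard Brownian motion $Z$ started at the origin, with law $P_0$ and expectation $E_0$. The annealed path measure is
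\[
Q_t=\frac1{S_t}\exp\Big\{-\int_0^tV(s,Z_s)ds\Big\}\,\p_\nu\otimes P_0,
\]
where $S_t$ is the survival probability. The Wiener sausage associated with a compact set $K$ is $\cW_t^K=\bigcup_{s\le t}(Z_s+K)$.

For immobile obstacles, the asymptotics of $S_t$ is due to Donsker and Varadhan \cite{DV}. Sznitman \cite{Szn} and Povel \cite{Pov} proved that the path is confined to a ball with radius of order $t^{1/(d+2)}$. Fukushima \cite{Fuk} proved that the sausage almost fills this ball, and this was refined on the lattice in \cite{BC,DFSX}.

The methods of these works largely fail for moving obstacles; see the survey \cite{ADS19}. The decay of $S_t$ was studied in \cite{Red,DGRS,PSSS}. For the path, Athreya, Drewitz and Sun \cite{ADS17} and \"Oz \cite{Oz} proved subdiffusivity when $d=1$. Athreya, Drewitz and Sun \cite{ADS24} proved an invariance principle for the lattice model when $d\ge6$ and the killing rate is small. We know of no limit theorem for the path in dimensions three, four and five.

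We need two definitions. The rate $\lambda(\nu)=-\lim t^{-1}\log S_t$ exists and is concave and strictly increasing (Section 2.1). We call $\nu$ \emph{regular} if
\[
\lambda(\nu+\theta)=\lambda(\nu)+\lambda'(\nu)\theta+O(\theta^2)\qquad(\theta\to0).
\]
By concavity, Lebesgue almost every $\nu>0$ is regular. For such $\nu$ we put
\[
\rho=\lambda'(\nu)>0,\qquad \beta=\frac{\nu\rho^2}{\kappa(2\pi\kappa)^{d/2}}.
\]
Next, for $\varphi,\psi:[0,1]\to\R^3$ let
\begin{equation}\label{form}
\cE(\varphi,\psi)=\beta\iint_{0<u<v<1}\frac{(\varphi_v-\varphi_u)\cdot(\psi_v-\psi_u)}{(v-u)^{5/2}}\,du\,dv .
\end{equation}
The fractional Morrey inequality gives $|\varphi_u-\varphi_v|^2\le C|u-v|^{1/2}\cE(\varphi,\varphi)$. Hence there is a continuous centered Gaussian process $X$ whose Cameron--Martin space is $\{\varphi\in H^{3/4}(0,1):\varphi_0=0\}$ with inner product $\cE$. On the whole line the same recipe gives fractional Brownian motion of Hurst index $1/4$, so $X$ is the version of that process with free ends.

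Our main results are the following two theorems. Convergence of processes is in law on $C([0,1],\R^d)$, under $Q_t$, as $t\to\infty$.

\begin{thm}\label{T1}
Let $d=3$ and let $\nu$ be regular. Then $(t^{-1/4}Z_{ut})_{0\le u\le1}$ converges to $X$.
\end{thm}

\begin{thm}\label{T2}
Let $B$ be a standard Brownian motion in $\R^d$.

(i) If $d=4$ and $\nu$ is regular, then $(\sqrt{(\log t)/t}\,Z_{ut})_{0\le u\le1}$ converges to $\beta^{-1/2}B$.

(ii) If $d\ge5$ and $\nu>0$, then $(t^{-1/2}Z_{ut})_{0\le u\le1}$ converges to $\sigma B$ for some constant $\sigma>0$.
\end{thm}

The third result is the counterpart of the filling theorem in \cite{Fuk}. The range of $X$ takes the place of the confinement ball.

\begin{thm}\label{T3}
Let $d=3$, let $\nu$ be regular, and let $K$ be compact with positive volume. Jointly with the convergence in Theorem \ref{T1}, $t^{-3/4}|\cW^K_t|$ converges in law to the volume of $X([0,1])$, which is almost surely positive.
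\end{thm}

\noindent{\bf Remark.} For $d=3,4$ the measure $Q_t$ is a one-dimensional Gibbs measure whose interaction decays like $|s-s'|^{-d/2}$. Such systems can have phase transitions, and regularity keeps us away from them. We do not know whether irregular intensities exist. Hard obstacles and dimensions $d\le2$ are not treated here.\medskip

We now describe the argument. Survival creates a deficit of obstacles of order $|x|^{2-d}$ around the particle, and the particle has to drag it along. This deficit is square integrable only for $d\ge5$. In Section 2 we compute the resulting force on the path exactly, and split it into a linear part and errors that change sign under time reversal. Section 3 contains the upper estimates. There we construct a sublinear expectation under which these errors behave like independent centered variables. In Section 4 we show that $Q_t$ is close enough to this expectation for the errors to be negligible. Integration by parts then identifies the limits.

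Several ingredients have precedents. A formal quadratic expansion of the action, for $d<2$, appears in \cite{BMB}. The symmetric semigroup of the obstacles seen from the particle was used by Redig \cite{Red}, and our sublinear expectation is its chessboard norm in the sense of reflection positivity \cite{FILS}. Embedding Ising spins by reflection is the idea behind cluster algorithms (see \cite{CP}), and reflections were applied to Wiener sausages in \cite{PS}. The two-sided shift in Proposition \ref{P1} is Pfister's \cite{Pfi}. Deriving Gaussian limits from integration by parts follows Johansson \cite{Joh}. Theorem \ref{T2}(ii) is deduced from \cite{KV}, as Betz and Spohn \cite{BS} did for pair interactions. For subdiffusive bounds under pair interactions, see \cite{BSS}.

\section{Lower estimates and linearization}
Constants $c,C$ depend on $d,\kappa,W,\nu$ and may change from line to line. For $I=[s,s']$ we write $Z(I)=Z_{s'}-Z_s$, and $D(I)$ is the diameter of $\{Z_r:r\in I\}$. A \emph{functional on $I$} is a function of the increments of $Z$ in $I$. In integrals over two times $r<r'$ we write $\tau=r'-r$. Put
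\[
g(s)=(1+|s|)^{-d/2},\qquad b(\ell)=\int_0^\ell\!\!\int_0^\infty g(r+r')\,dr'dr=\int_0^\infty(\ell\wedge s)g(s)\,ds .
\]
For $\ell\ge1$, $b(\ell)$ is of order $\sqrt\ell$, $\log2\ell$ and $1$ when $d=3$, $d=4$ and $d\ge5$, respectively.

\subsection{Interaction between time intervals}
Integrating out the obstacles, the law of $Z$ under $Q_t$ is $S_t^{-1}e^{-\nu H_{[0,t]}}P_0$, where
\[
H_A(Z)=\n\Big[1-\exp\Big\{-\int_AW(Y_s-Z_s)ds\Big\}\Big].
\]
For $r\in I$, let $h^I_-(r,y)$ be the $\n$-expectation of $\exp\{-\int_{I\cap(-\infty,r]}W(Y_s-Z_s)ds\}$ given $Y_r=y$. Define $h^I_+$ in the same way with $I\cap[r,\infty)$, and set
\[
e^I_\pm(r,y)=W(y-Z_r)h^I_\pm(r,y),\qquad e^I_\pm(r)=\int e^I_\pm(r,y)dy .
\]
Since $p_s*W\le Cg(s)$, Jensen's inequality and a first moment bound give, for every path,
\begin{equation}\label{h}
c\le h^I_\pm\le1,\qquad 0\le h^{I'}_\pm-h^I_\pm\le C(1+\dist(r,\partial I'))^{1-d/2}\quad(r\in I'\subset I).
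\end{equation}
Decomposing according to the first or the last killing time, we get $H_I=\int_Ie^I_\pm(r)dr$. Similarly, if $I$ lies to the left of $I'$,
\begin{equation}\label{U}
U(I,I'):=H_I+H_{I'}-H_{I\cup I'}=\int_I\!\int_{I'}\!\iint e^I_-(r,y)\,p_\tau(y'-y)\,e^{I'}_+(r',y').
\end{equation}
For any set $A$ disjoint from $I$, the inequality $1-e^{-x}\le x$ gives
\begin{equation}\label{Ub}
0\le H_I+H_A-H_{I\cup A}\le C\int_I\!\int_Ag(r-r')\le Cb(|I|).
\end{equation}
Thus $\log S_t$ is superadditive and $\log S_{2t}\le2\log S_t+Cb(t)$. It follows that $\lambda=\lambda(\nu)$ exists and
\begin{equation}\label{S}
e^{-Cb(t)}\le e^{\lambda t}S_t\le1\qquad(t\ge1).
\end{equation}
H\"older's inequality shows that $\lambda$ is concave. It is strictly increasing because $H_I\ge c|I|$.

\subsection{Shifts of the path}
For $r<r'$ and $u$ in $I$ define the vectors
\[
j^I(r,r')=\iint e^I_-(r,y)\,\frac{y'-y}{\kappa\tau}\,p_\tau(y'-y)\,e^I_+(r',y')\,dy\,dy',\qquad J^I(u)=\iint_{r<u<r'}j^I(r,r').
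\]
Note that $|j^I|\le C\tau^{-1/2}g(\tau)$. An \emph{$(n,\ell)$-zigzag} is a function $f$ whose derivative equals a unit vector and its negative alternately on $n$ consecutive intervals of length $\ell$, and vanishes elsewhere. For $d=3$ we allow only $n=1$.

\begin{lem}\label{L1}
For Lipschitz $f$, the derivative of $H_I(Z+\theta f)$ at $\theta=0$ is
\begin{equation}\label{force}
\partial_fH_I=\iint_{r<r'}(f_{r'}-f_r)\cdot j^I(r,r')=\int_If'_u\cdot J^I(u)\,du .
\end{equation}
If $f$ is an $(n,\ell)$-zigzag, then $H_I(Z+\theta f)\le H_I+\theta\,\partial_fH_I+C\theta^2n\ell(1+b(\ell))$ for all $\theta\in\R$.
\end{lem}

\pf Suppose first that $W$ is smooth. The functions $k_\pm=1-h_\pm$ solve $\mp\partial_uk_\pm=\frac\kappa2\Delta k_\pm+e_\pm$. By Duhamel's formula, $J(u)=\int k_-\nabla k_+\,dy$. This vanishes at both ends of $I$, and
\[
J'(u)=\int(e_-\nabla k_++e_+\nabla k_-)\,dy=\int\nabla W(y-Z_u)\,h_-h_+\,dy .
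\]
Differentiating the definition of $H_I$ gives $\partial_fH_I=-\int_If\cdot J'$, and \eqref{force} follows.

The function $h^\theta(r,y)=h_-(r,y+\theta f_r)$, computed for the path $Z+\theta f$, solves
\[
\partial_rh^\theta=\tfrac\kappa2\Delta h^\theta-W(y-Z_r)h^\theta+\theta f'_r\cdot\nabla h^\theta .
\]
Also $p_{r-u}*|\nabla h_-(u,\cdot)|\le C\int_0^\infty s^{-1/2}g(r-u+s)ds$. Hence the $\theta$-derivative of $h^\theta(r,y)$ at $0$ is bounded by $Cm(r)$, where
\[
m(r)=\int|f'_u|(1+|r-u|)^{(1-d)/2}du .
\]
The same holds for $h_+$. Differentiating \eqref{force} in these moving coordinates, we obtain for every path
\begin{align*}
|\partial_f^2H_I|&\le C\iint\Big\{\frac{|f_{r'}-f_r|^2}{\tau}+\frac{|f_{r'}-f_r|}{\sqrt\tau}\,(m(r)+m(r'))\Big\}g(\tau)\\
&\le C\iint\frac{|f_{r'}-f_r|^2}{\tau}\,g(\tau)+C\int m^2 .
\end{align*}
For a zigzag, $\int|f_{r+\tau}-f_r|^2dr\le(\ell\wedge\tau)\,\tau n\ell$, so the first term is at most $Cn\ell b(\ell)$. The second is at most $Cn\ell$ for $d\ge4$, by Young's inequality, and at most $C\ell\log^2(2+\ell)$ for $d=3$.

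These constants depend on $W$ only through $a$ and $\sup W$. For general $W$, we mollify and pass to the limit in the integrated form of \eqref{force} and in the Lipschitz bound just proved for its right hand side.\fin

For Lipschitz $f$ with $f_0=0$ define
\[
\xi_f=\int_0^tf'\cdot dZ+\nu\,\partial_fH_{[0,t]} .
\]

\begin{prop}\label{P1}
(i) If $f$ is an $(n,\ell)$-zigzag, then $Q_t[e^{\theta\xi_f}]\le\exp\{C\theta^2n\ell(1+b(\ell))\}$.

(ii) Let $I\subset[0,t]$ have length $\ell\ge1$ and let $k\ge0$. For $v\in\R^d$,
\begin{gather}
Q_t[k(Z(I)+v)+k(Z(I)-v)]\ge2e^{-C|v|^2b(\ell)/\ell}\,Q_t[k(Z(I))],\label{shift}\\
Q_t[k(Z(I))]\le C(b(\ell)/\ell)^{d/2}\textstyle\int k.\label{dens}
\end{gather}

(iii) Let $X^t_u=Z_{ut}/a_t$ and $f_r=a_t\varphi_{r/t}$, where $\varphi$ is piecewise linear and $\varphi_0=0$. Let $\Lambda$ be a continuous linear functional on $C([0,1],\R^d)$. If $Q_t|\xi_f-\Lambda(X^t)|\to0$, then $\Lambda(X^t)$ converges to a centered normal law with variance $\Lambda(\varphi)$.
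\end{prop}

\pf For a zigzag and $F\ge0$, the Cameron--Martin formula and Lemma \ref{L1} give
\[
Q_t[F(Z-\theta f)]\ge e^{-C\theta^2n\ell(1+b(\ell))}\,Q_t[F(Z)e^{-\theta\xi_f}].
\]
Taking $F=1$ proves (i). Taking $n=1$, $\theta=\pm|v|/\ell$ and adding proves \eqref{shift}. Averaging \eqref{shift} over $|v|^2\le\ell/b(\ell)$ proves \eqref{dens}.

For (iii), differentiate the Cameron--Martin formula to get $Q_t[\partial_fF]=Q_t[F\xi_f]$ for $F=e^{i\theta\Lambda(X^t)}$. So $\chi(\theta)=Q_t[F]$ satisfies $\chi'=-\theta\Lambda(\varphi)\chi+o(1)$, uniformly in $\theta$.\fin

\subsection{Linearization of the force}
Let $d\in\{3,4\}$, let $\nu$ be regular and let $|f'|\le1$. For $|I|\ge1$ define
\[
\cL_I=\frac\beta\nu\iint_{r,r'\in I,\ \tau\ge1}\frac{(f_{r'}-f_r)\cdot(Z_{r'}-Z_r)}{\tau^{1+d/2}},\qquad\cR_I=\partial_fH_I-\cL_I .
\]
Let $I_-$ and $I_+$ be the left and right halves of $I$. Put $\Delta_I=\cR_I-\cR_{I_-}-\cR_{I_+}$ if $|I|\ge2$, and $\Delta_I=\cR_I$ otherwise. Then
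\begin{equation}\label{tel}
\cR_I=\textstyle\sum_{I'}\Delta_{I'},
\end{equation}
where $I'$ runs over the dyadic subintervals of $I$ of length at least one.

For a functional $F$ on $I$, let $\check F$ be its value on the time-reversed path. We call $F$ \emph{odd} if $\check F=-F$. Since $\check H_I=H_I$, the functionals $\partial_fH_I$, $\cL_I$ and $\Delta_I$ are odd whenever $f$ is affine on $I$.

We measure the regularity of the path by
\[
M_I=\sup_{I'}\frac{\big|H_{I'}-\rho|I'|\big|}{|I'|^{3/4}},\qquad D^*_I=\sup_{I'}\frac{D(I')}{|I'|^{1/4}},
\]
with suprema over intervals $I'\subset I$ of length at least one. If $I'\subset I\subset I''$, then $\int_{I'}e^{I''}_\pm=H_{I'}+O(b(|I'|))$ by \eqref{Ub}, and so
\begin{equation}\label{ebar}
\Big|\int_{I'}(e^{I''}_\pm(r)-\rho)\,dr\Big|\le C(1+M_I)|I'|^{3/4}.
\end{equation}

\begin{lem}\label{L2}
For every path and every $I$ of length $L\ge1$,
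\[
|\Delta_I|\le C(1+M_I)(1+D_I^*)\,b(L)\log2L+C\int_{I_-}\!\int_{I_+}\frac{|Z_{r'}-Z_r|^3}{(1+\tau)^{1+d/2}} .
\]
\end{lem}

\pf The case $L<2$ is immediate. Let $L\ge2$ and let $m$ be the midpoint of $I$. Pairs $r,r'$ in the same half contribute only through the change of $e_\pm$ between $I$ and that half. By \eqref{h} their total is at most
\[
C\int_I(1+|r-m|)^{1-d/2}dr\int_0^L\sqrt\tau\,g(\tau)d\tau\le Cb(L)\log2L .
\]
Pairs in different halves with $\tau<1$ contribute $O(1)$. For $\tau\ge1$, expanding the Gaussian kernel gives
\[
j^I(r,r')=\frac{c_0}{\kappa}\tau^{-1-d/2}\Big\{e^I_-(r)e^I_+(r')(Z_{r'}-Z_r)+O\big(1+|Z_{r'}-Z_r|^3/\tau\big)\Big\}.
\]
The error term here is within the claimed bound.

It remains to replace $e^I_+$, and then $e^I_-$, by $\rho$. The two steps are alike. Fix $r\in I_-$ and a dyadic $T\ge\frac12\max(1,m-r)$, and consider the $r'\in I_+$ with $\tau\in[T,2T]$ and $\tau\ge1$. On this interval the integrand of $\cL_I$ is bounded by $CD_I^*T^{1/4-d/2}$. Its oscillation on subintervals of length $l\ge1$ is at most $CD_I^*l^{1/4}T^{-d/2}$. Approximate it by step functions on successive dyadic subdivisions, down to length about one. By \eqref{ebar}, the refinement to length $l$ changes the integral against $e^I_+-\rho$ by at most
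\[
C\,\frac Tl\cdot D_I^*l^{1/4}T^{-d/2}\cdot(1+M_I)l^{3/4}=CD_I^*(1+M_I)T^{1-d/2}.
\]
The first approximation and the final remainder obey the same bound. Sum over the $O(\log2L)$ refinements and over $T$, and integrate over $r$.\fin

\section{Upper estimates}
\subsection{Time reversal and a sublinear expectation}
The configuration $\eta_s=\{Y^i_s-Z_s\}$ is a stationary Markov process under $\p_\nu\otimes P_0$. Given $Z$, each $\eta_s$ is Poisson with intensity $\nu$. On the real $L^2$ space of this Poisson law define, for a functional $F$ on an interval of length $\ell$, identified with $[0,\ell]$,
\[
T_\ell(F)\phi(\eta)=e^{\lambda\ell}\,\mathbb E_\nu\otimes E_0\Big[F\,e^{-\int_0^\ell V(s,Z_s)ds}\phi(\eta_\ell)\,\Big|\,\eta_0=\eta\Big],\qquad T_\ell=T_\ell(1).
\]
Products of these operators correspond to concatenation of time intervals. Conditioning on $Z$ shows that $\|T_\ell(F)\|\le e^{\lambda\ell}E_0|F|$. Since $\n$ is invariant under translation and time reversal, $T_\ell(F)^*=T_\ell(\check F)$. For $F\ge0$ we put
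\[
\Es[F]=\|T_\ell(F)\|,\qquad\text{and in general}\quad\|F\|_p=\Es[|F|^p]^{1/p}.
\]

Let $F\ge0$ be integrable and $A=T_\ell(F)^*T_\ell(F)$. For bounded $\phi$ we have $\br{\phi,A^n\phi}\le\sup\phi^2\,\br{1,A^n1}$. By the spectral theorem, $\|A\|=\lim\br{1,A^n1}^{1/n}$, and the normalized vectors $A^n1$ asymptotically attain the norm of $T_\ell(F)$. With \eqref{S} this gives
\begin{equation}\label{chess}
\Es[F]=\lim_{n\to\infty}Q_{2n\ell}[F_1\cdots F_{2n}]^{1/2n},
\end{equation}
where $F_k$ is alternately $\check F$ and $F$ on the $k$th interval of length $\ell$. In particular $\|T_\ell\|=1$, and $0\le T_\ell\le1$ because $T_\ell=T_{\ell/2}^2$.

Thus $\Es$ is a supremum of positive measures of mass at most one, and the inequalities of Markov, H\"older and Minkowski hold for it. Regarding $F$ as a functional on a larger interval can only decrease $\Es[F]$, so we omit the interval from the notation. For nonnegative functionals $F_k$ on non-overlapping intervals, and $F\ge0$ on $[0,t]$ with $t\ge1$,
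\begin{equation}\label{sub}
\Es\Big[\prod_kF_k\Big]\le\prod_k\Es[F_k],\qquad Q_t[F]\le e^{Cb(t)}\,\Es[F].
\end{equation}
The first inequality plays the role of independence. The next lemma shows that odd functionals behave as if they were centered.

\begin{lem}\label{L3}
Let $A_1,\dots,A_N$ be odd functionals on non-overlapping intervals, with $\|A_k\|_4\le\sigma$ and $\|A_k\|_p\le\sigma'\sqrt p$ for all $p\ge2$. Then for $p\ge2$,
\[
\Big\|\sum_kA_k\Big\|_p\le C\sigma\sqrt{pN}+C\sigma'\min(p,\sqrt{pN}).
\]
\end{lem}

\pf Let $A$ be odd, $T=T_\ell$ and $T'=T_\ell(A)$. Then $T'$ is antisymmetric, so $\br{\phi,T'\phi}=0$. Since $\|T\phi\|^2+\|(1-T)\phi\|^2\le\|\phi\|^2$,
\begin{equation}\label{anti}
\|(T+T')\phi\|^2=\|T\phi\|^2-2\br{(1-T)\phi,T'\phi}+\|T'\phi\|^2\le\|\phi\|^2+2\|T'\phi\|^2 .
\end{equation}
As $\|T'\|\le\Es|A|$, we get $\Es[e^A]\le1+2\Es[A^2e^{|A|}]$. Hence $\Es[e^{\theta A_k}]$ is at most $e^{C\theta^2\sigma^2}$ for $|\theta|\le1/\sigma'$, and at most $e^{C\theta^2\sigma'^2}$ for all $\theta$. Now use \eqref{sub} and $|x|^p\le(p/\theta)^p(e^{\theta x}+e^{-\theta x})$. Take once $\theta=\min(\sqrt{p/N}/\sigma,1/\sigma')$ and once $\theta=\sqrt{p/N}/\sigma'$.\fin

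\begin{lem}\label{L4}
Let $|I|=\ell$ and $p\ge2$. Then $\|D(I)\|_p\le C\sqrt{p\ell}$. If $\nu$ is regular and $\ell\ge1$, then
\[
\|H_I-\rho\ell\|_p\le C\sqrt{p\ell},\qquad\|M_I\|_p\le C\sqrt{p+\log\ell}.
\]
\end{lem}

\pf For $\ell\le1$, the bound $\|Z(I)\|_p\le C\sqrt{p\ell}$ follows from $\Es\le e^{\lambda\ell}E_0$. Increments are odd, so Lemma \ref{L3} extends it to all $\ell$. Dyadic chaining gives the bound on $D(I)$.

By \eqref{chess} and \eqref{Ub}, for small $\theta$,
\begin{align*}
\log\Es[e^{-\theta(H_I-\rho\ell)}]&\le\ell\{\lambda(\nu)+\rho\theta-\lambda(\nu+\theta)\}+C|\theta|b(\ell)\\
&\le C\theta^2\ell+C|\theta|\sqrt\ell .
\end{align*}
The last bound holds for all other $\theta$ as well, because $H_I\le C\ell$. This proves the second estimate. Up to an additive constant, $M_I$ is a maximum over $O(\ell^2)$ intervals with endpoints on a grid. Using the exponent $p+\log\ell$ gives the third estimate.\fin

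\subsection{Reflection and confinement in dimension three}
In this subsection $d=3$. The loss $e^{C\sqrt t}$ in \eqref{sub} is too large to give tightness, so we first estimate the path under $Q_t$ directly.

Let $\widetilde Q$ be the law of $x+Z$ under $dx\otimes Q_t$. Fix a plane $\Pi$ with reflection $\vartheta$, and call one of its sides positive. Let $\bar Z$ be the path folded onto that side, and let $\sigma_s=\pm1$ be the side of $Z_s$. Under $\int P_x\,dx$, given $\bar Z$, the excursions from $\Pi$ carry independent fair signs. Define $\bar Y$ and $\sigma'_s$ in the same way for an obstacle. Then
\[
W(Y_s-Z_s)=\alpha^+_s+\alpha^-_s\sigma_s\sigma'_s,\qquad\alpha_s^\pm=\tfrac12\big\{W(\bar Y_s-\bar Z_s)\pm W(\vartheta\bar Y_s-\bar Z_s)\big\}.
\]
Both $\alpha_s^\pm$ are nonnegative, since $W$ is radially nonincreasing. Set
\[
\cK(r,r')=\n\big[e^{-\int_0^t\alpha^+}\alpha^-_r\alpha^-_{r'}\,;\ Y\text{ avoids $\Pi$ between $r$ and $r'$}\big].
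\]

\begin{lem}\label{L5}
Let $A,A'$ be disjoint sets of times, determined by $\bar Z$ and contained in finitely many excursions. Then
\begin{equation}\label{ferro}
\begin{split}
&\widetilde Q(\sigma=1\text{ on }A,\ \sigma=-1\text{ on }A'\mid\bar Z)\\
&\qquad\le e^{-2\nu\int_A\int_{A'}\cK}\,\widetilde Q(\sigma=1\text{ on }A\cup A'\mid\bar Z).
\end{split}
\end{equation}
Moreover, let $a\le R\le\sqrt\ell$ and $\ell/8\le|r-r'|\le\ell$. If $\bar Z_r$ and $\bar Z_{r'}$ are within $200R$ of each other and at distance at least $2R$ from $\Pi$, then $\cK(r,r')\ge cR^2\ell^{-5/2}$.
\end{lem}

\pf Expand $\exp\{-\int\alpha^-\sigma\sigma'\}$ and average over $\sigma'$. Terms of odd order vanish, and each product of the $\sigma'_s$ has mean $0$ or $1$. So, up to a function of $\bar Z$, $-H_{[0,t]}$ is a nonnegative mixture of monomials $\sigma_{s_1}\cdots\sigma_{s_{2k}}$. Its total mass is at most $\n[1-e^{-\int\alpha^+}]<\infty$, and its quadratic part is $\iint_{r<r'}\cK\sigma_r\sigma_{r'}$.

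Remove $\nu\int_A\int_{A'}\cK\sigma_r\sigma_{r'}$ from $-\nu H_{[0,t]}$. The exponential of the rest is still a nonnegative mixture of monomials. Given the signs on $A\cup A'$, the mean of a monomial is largest when they are all positive. Restoring the removed term gives \eqref{ferro}.

For the second claim, condition on $Y_r=y$ and $Y_{r'}=y'$ within distance $a$ of $\bar Z_r$ and $\bar Z_{r'}$. The transition density of paths avoiding $\Pi$ is
\[
p_\tau(y'-y)\big(1-e^{-2\dist(y,\Pi)\dist(y',\Pi)/\kappa\tau}\big)\ge cR^2\ell^{-5/2}.
\]
Under the conditioned law, $Y_s$ has density at most $C\,\dist(s,\{r,r'\})^{-3/2}$. Indeed, only the normal coordinate between $r$ and $r'$ is not Gaussian. It is a three-dimensional Bessel bridge, hence a mixture of moduli of Gaussian vectors whose variance $v$ is that of the Brownian bridge, and such a modulus has density at most $Cv^{-1/2}$. So $\int\alpha^+$ has bounded conditional mean, and Jensen's inequality finishes the proof.\fin

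The first consequence is a local form of \eqref{sub}.

\begin{lem}\label{L6}
Let $t\ge2$ and let $F\ge0$ be a functional on $I\subset[0,t]$, where $|I|=\ell\ge1$. Then $Q_t[F]\le t^Ce^{C\sqrt\ell}\,\Es[F]$.
\end{lem}

\pf Let $\Psi(x)=E_0[e^{-\nu H_{[0,t]\setminus I}}\mid Z(I)=x]$. By \eqref{Ub},
\[
Q_t[F]\le e^{C\sqrt\ell}\,Q_\ell[F\,\Psi(Z_\ell)]\,/\,Q_\ell[\Psi(Z_\ell)].
\]
The function $\Psi(x)$ is an average over two independent Brownian paths issued from $0$ and $x$. Fold them in the plane bisecting these points. The expansion in Lemma \ref{L5} shows that the average is larger when the two initial signs agree, that is, $\Psi(x)\le\Psi(0)$. By \eqref{U}, $\log\Psi$ is $Ct^2$-Lipschitz.

Next, \eqref{ferro} for $Q_\ell$, with $A=\{0\}$ and $A'=\{\ell\}$, shows that the density of $Z_\ell$ is radially nonincreasing. By \eqref{sub} and Lemma \ref{L4}, $Q_\ell(|Z_\ell|\le C\ell)\ge1/2$. Hence $Q_\ell(|Z_\ell|\le t^{-2})\ge t^{-C}$, and so $Q_\ell[\Psi(Z_\ell)]\ge t^{-C}\Psi(0)$. Now apply \eqref{sub} to $Q_\ell[F]$.\fin

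The second consequence controls the passage from one time scale to the next.

\begin{lem}\label{L7}
Divide $I\subset[0,t]$, of length $\ell$, into $N\ge2$ equal blocks $I_k$. For $a\le R\le\sqrt\ell$,
\[
Q_t\Big(D(I)>110R,\ \max_kD(I_k)\le R\Big)\le\sum_{n\ge1}N^{Cn}\exp\Big\{-\frac{cnR^2}{N\sqrt\ell}\Big\}.
\]
\end{lem}

\pf We use only the planes $\{x^i=10Rm\}$, $m\in\Z\setminus\{0\}$, with the origin on the positive side. Let $\pi$ be the periodic folding of $\R^3$ onto $[0,10R]^3$. Then $\pi(Z)=\pi(\bar Z)$ for each of these planes. Let $x_k$ be the position at the beginning of $I_k$. For a nonempty $\cO\subset\{1,\dots,N\}$, let $E_\cO$ be the event that

(a) each coordinate of $\pi(Z)$ oscillates by at most $R$ on each block;

(b) for each $i$, at least $N/2$ of the $x_k^i$ are $\le R$, and at least $N/2$ are $\ge-R$;

(c) $\cO=\{k:|x_k|_\infty\ge30R\}$.

\noindent By (a), each coordinate of $Z$ oscillates by at most $2R$ on a block. With (b) this gives $|x_k|_\infty\le(2N+1)R$. Translating the coordinatewise median of the $x_k$ into $[-R,R]^3$, we see that the probability in the lemma is at most $R^{-3}\sum_\cO\widetilde Q(E_\cO)$.

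Fix $\cO$ and put $n=|\cO|$. Fold successively in the planes $x^1=30R+2^j\cdot10R$, for $j=\lceil\log_2N\rceil,\dots,0$. Before the fold with index $j$ we have $\max_kx_k^1\le30R+2^{j+1}\cdot10R$. So the points that move remain in $\{x^1\ge30R\}$, and (a)--(c) are preserved. Given the folded path, the current event allows at most $2^n$ sign patterns for $(x_k)$. By \eqref{ferro}, each is at most as likely as the pattern with all signs positive. Doing this in all six directions, we obtain
\[
\widetilde Q(E_\cO)\le N^{Cn}\,\widetilde Q\big(E_\cO,\ \max_k|x_k|_\infty\le40R\big).
\]

On the last event, at least $n/6$ of the points indexed by $\cO$ lie beyond $30R$ in a common direction, say $x_k^1\ge30R$. Let $A'$ be the union of the blocks with $x_k^1\ge30R$, and $A$ the union of those with $x_k^1\le R$. Fold in $\{x^1=20R\}$. A folded point with first coordinate at most $R$ either satisfies $x_k^1\le R$ or has its index in $\cO$. Hence, given $\bar Z$, there are at most $4^n$ possible pairs $(A,A')$.

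For each pair, $|A|\ge\ell/2$ and $|A'|\ge n\ell/6N$. On $A\cup A'$ the folded path lies in $[-42R,42R]^3$, at distance at least $8R$ from the plane. Lemma \ref{L5} bounds the conditional probability of the pair by $\exp\{-cnR^2/N\sqrt\ell\}$. The folded paths in question have $\widetilde Q$-measure at most $CR^3$, since $x_1$ is confined to a box of that volume. Summing over $\cO$ proves the lemma.\fin

\begin{prop}\label{P2}
Let $d=3$ and $p\ge8$. For large $t$ and all $I\subset[0,t]$,
\begin{equation}\label{mom}
Q_t[D(I)^p]\le C_p\big(|I|+(\log t)^{C_p}\big)^{p/4}.
\end{equation}
If $\nu$ is regular and $\epsilon>0$, then $Q_t(M_{[0,t]}+D^*_{[0,t]}>t^\epsilon)\le t^{-10}$ for large $t$.
\end{prop}

\pf Let $|I|=\ell\ge(\log t)^4$. Lemma \ref{L6}, and Lemma \ref{L4} with exponent $\sqrt\ell$, give
\begin{equation}\label{apriori}
Q_t(D(I)>C\ell^{3/4})\le e^{-c(\log t)^2}.
\end{equation}
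For regular $\nu$ the same holds for $|H_I-\rho\ell|$.

Now let $\ell\ge\ell_1=(\log t)^{20}$. Apply Lemma \ref{L7} with $R=\sqrt\ell$ and $N=\lceil\ell^{2/5}\rceil$, and use \eqref{apriori} for the blocks. This yields $Q_t(D(I)>110\sqrt\ell)\le e^{-c(\log t)^2}$. By \eqref{sub} and Lemma \ref{L4}, each moment of $D([0,t])$ grows at most polynomially in $t$. So these exceptional events contribute $O(1)$ to $p$th moments.

Put $m(\ell)=\sup_{|I|=\ell}Q_t[D(I)^p]$. By \eqref{apriori}, $m(\ell)\le C_p(\log t)^{15p}$ for $\ell\le\ell_1$. For $\ell\ge\ell_1$, integrate Lemma \ref{L7} over $R\in[a,\sqrt\ell]$ with $N$ fixed:
\[
m(\ell)\le110^pN\,m(\ell/N)+C_{N,p}\,\ell^{p/4}.
\]
Choose $N$ with $110^pN^{1-p/4}\le1/2$ and iterate until the length falls below $\ell_1$. If $\ell\ge(\log t)^{C_p}$, there are enough steps to absorb $(\log t)^{15p}$, and $m(\ell)\le C_p\ell^{p/4}$. Since $m$ is nondecreasing, \eqref{mom} follows.

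The last assertion follows by a union bound over intervals with endpoints on a unit grid. For $D^*$ use \eqref{mom} with $p$ large. For $M$ use the version of \eqref{apriori} for $H_I$, and $H_I\le C|I|$ on shorter intervals.\fin

\subsection{The logarithmic gain in dimension four}
In this subsection $d=4$. To start an induction on scales we must first exclude diffusive behavior. The idea is that a diffusive path would be nearly a martingale, whereas the present obstacles carry information about its future.

\begin{lem}\label{L8}
$\|Z_\ell\|_{12}=o(\sqrt\ell)$ as $\ell\to\infty$.
\end{lem}

\pf Let $z$ be the first coordinate of $Z$, and put $T'_s=T_s(z_s)$ and $T''_s=T_s(z_s^2)$. Expanding the square and using the antisymmetry of $T'_s$, we have
\begin{equation}\label{double}
\br{\phi,T''_{2s}\phi}=2\br{T_s\phi,T''_s\phi}-2\|T'_s\phi\|^2 .
\end{equation}

\emph{Step 1.} Suppose the lemma is false. Then there is $c_1>0$ such that, for every $L$, we have $\Es[e^{\theta z_L}]\ge1+c_1L\theta^2$ along some sequence $\theta\to0$. Otherwise \eqref{sub}, with $\theta=\pm(c_1\ell)^{-1/2}$, would give $\limsup\|z_\ell\|_{12}/\sqrt\ell\le C\sqrt{c_1}$ for every $c_1$.

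For such $\theta$, choose a unit vector $\phi$ that attains the norm of $T_L(e^{\theta z_L})$ up to $|\theta|^3$. As noted before \eqref{chess}, we may take $\phi=T_u(F)1$ with $F\ge0$. As $\theta\to0$ we have $\|T_L\phi\|\to1$, hence $\|\phi-T_s\phi\|\to0$ for each $s$. Expanding in $\theta$ and using \eqref{anti},
\[
2c_1L\le2\|T'_L\phi\|^2+\br{\phi,T''_L\phi}+o(1)\le3\br{\phi,T''_L\phi}+o(1).
\]
The second inequality holds because the left side of \eqref{double} is nonnegative. By \eqref{double}, this lower bound on $\br{\phi,T_s''\phi}/s$ passes from $s=L$ to $s=L/2,L/4,\dots$

Let $L\to\infty$ along powers of two and take a diagonal sequence. We obtain unit vectors $\phi_n=T_{u_n}(F_n)1$, with $F_n\ge0$ and $\|\phi_n-T_1\phi_n\|\to0$, such that
\[
v(s)=\lim_n\br{\phi_n,T''_s\phi_n}\ge c_1s/2\qquad(s=1,2,4,\dots).
\]
Put $w(s)=\limsup_n\|T'_s\phi_n\|$. By \eqref{double}, $v(s)/s$ decreases along powers of two, and there $w(s)^2=v(s)-v(2s)/2=o(s)$. The identity $T'_{s+s'}=T'_sT_{s'}+T_sT'_{s'}$ shows that $w$ is subadditive. Binary expansion then gives $w(s)=o(\sqrt s)$ for real $s\to\infty$.

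\emph{Step 2.} Choose $m_n\to\infty$ with $\|\phi_n-T_{m_n}\phi_n\|\to0$. Run the system on $[-m_n-u_n,m_n+u_n]$ with $Z_0=0$. Weight it by $e^{2\lambda(m_n+u_n)-\int V}$, by $\check F_n$ on the first $u_n$ units of time, and by $F_n$ on the last $u_n$ units. The resulting measure $\mu_n$ has mass tending to one. It is dominated by $\Es$ on $[-m_n,m_n]$, and $\mu_n[z_s^2]\to v(s)$. If $G$ depends only on the past up to time $r\ge0$, the Markov property gives
\begin{equation}\label{mart}
\limsup_n|\mu_n[G\,(z_{r+s}-z_r)]|\le w(s)\sup|G| .
\end{equation}
If $r=0$ and $G$ is a function of $\eta_0$, the Cauchy--Schwarz inequality allows us to replace $\sup|G|$ by $\limsup\mu_n[G^2]^{1/2}$. Below we let $n\to\infty$ first, and then $\ell\to\infty$ along powers of two.

Let $\psi(x)=\sqrt\ell\,x^1p_\ell(x)$ and $\psi_r=p_r*\psi$. Then $\int\psi=0$, $\int\psi^2\le C$ and
\[
\psi_r(x)=\frac{\ell^{3/2}}{\ell+r}\,x^1p_{\ell+r}(x),\qquad|\psi_r|\le\frac{C\ell^{3/2}}{(\ell+r)^{5/2}},\qquad|\nabla\psi_r|\le\frac{C\ell^{3/2}}{(\ell+r)^3}.
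\]
Under $\mu_n$, given $Z$, the configuration $\eta_0$ is Poisson with intensity $\nu(1-k_-)(1-k_+)$, where $k_\pm=1-h_\pm(0,\cdot)$. By Duhamel's formula, $\int|\psi|k_\pm\le C$. Times beyond $\ell$ contribute at most $C/\ell$ to $k_\pm$, and $|\psi|\le C/\ell$. Hence $\int|\psi|k_-k_+\le Cb(\ell)/\ell$. So $\Phi=\sum_{x\in\eta_0}\psi(x)$ satisfies $\mu_n[\Phi^2]\le C$ and
\[
\mu_n[\Phi\mid Z]=-\nu(\Gamma_-+\Gamma_+)+o(1),\qquad\Gamma_\pm=\textstyle\int\psi k_\pm .
\]
Fix a large $N$. Applying \eqref{mart} to $\Phi$ and to $\Gamma_-$, we find
\begin{equation}\label{contra}
\mu_n[z_{2N\ell}\,\Gamma_+]=o(\sqrt\ell).
\end{equation}

On the other hand, $\Gamma_+=\int_{r>0}\int\psi_r(y)e_+(r,y)\,dy\,dr$. By \eqref{h} and the bounds on $\psi_r$, uniformly in the path,
\[
\Gamma_+=\int_0^{N\ell}\psi_r(Z_r)\,e_+^{[r,r+\sqrt\ell]}(r)\,dr+O(N^{-3/2})+o(1).
\]
The integrand is determined by time $r+\sqrt\ell$. So \eqref{mart} and Lemma \ref{L4} give
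\[
\mu_n[z_{2N\ell}\,\Gamma_+]\ge\int_0^{N\ell}\mu_n\big[z_r\psi_r(Z_r)\,e_+^{[r,r+\sqrt\ell]}(r)\big]dr-\frac{C\sqrt\ell}N-o(\sqrt\ell).
\]
Here $z_r\psi_r(Z_r)\ge0$ and $e_+\ge c$. By $v(\ell)\ge c_1\ell/2$ and Lemma \ref{L4}, for $r\in[\ell,(1+c)\ell]$ the event $\{|z_r|\ge c\sqrt\ell,\ |Z_r|\le C\sqrt\ell\}$ has probability at least $c$. The integral is therefore at least $c\sqrt\ell$, with $c$ independent of $N$. For large $N$ this contradicts \eqref{contra}.\fin

Put $J_I=\int_IJ^I(u)du$. Its coordinates are $\partial_fH_I$ for linear $f$, and we now use $\cL_I,\cR_I,\Delta_I$ for the corresponding vectors.

\begin{prop}\label{P3}
Let $d=4$, let $\nu$ be regular, and let $p\ge4$ and $|I|=\ell\ge1$. Then
\[
\|\nu J_I-\beta(\log\ell)Z(I)\|_p\le C\sqrt{p\ell}\,\log p,\qquad\|D(I)\|_p\le Cp\sqrt{\ell/\log2\ell}.
\]
\end{prop}

\pf For $I\subset I'$ and every path,
\begin{equation}\label{local}
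\Big|\int_IJ^{I'}(u)du-J_I\Big|\le C\sqrt\ell .
\end{equation}
Indeed, pairs $r<u<r'$ not contained in $I$ contribute at most $C(1+\dist(u,\partial I))^{-1/2}$ to $J^{I'}(u)$. By \eqref{h}, the remaining pairs change the integral by at most $C\log2\ell$.

Apply \eqref{chess} to $e^{\theta A}$, where $A$ is a coordinate of the odd functional $Z(I)+\nu J_I$. By \eqref{local}, the product there equals $\exp\{\theta\xi_f+O(n|\theta|\sqrt\ell)\}$ for a $(2n,\ell)$-zigzag $f$. Proposition \ref{P1}(i) and Lemma \ref{L4} then give
\begin{equation}\label{J}
\|J_I\|_p\le C\sqrt{p\ell\log2\ell}.
\end{equation}
Next, for $I=[s,s']$ we have $\nu\cL_I=\beta\int_1^\ell\tau^{-2}\int_0^\tau(Z_{s'-u}-Z_{s+u})\,du\,d\tau$. So Lemma \ref{L4} gives
\begin{equation}\label{Lin}
\|\nu\cL_I-\beta(\log\ell)Z(I)\|_p\le C\sqrt{p\ell}.
\end{equation}
From \eqref{local} and \eqref{Lin} we get $\|\Delta_I\|_p\le C\sqrt{p\ell}$.

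For $j\ge1$, let $x_j$ be the supremum of $\|Z_l\|_{12}/\sqrt l$ over $2^{j-1}\le l<2^j$. Suppose $\ell$ lies in this range. Lemma \ref{L4} and dyadic chaining give $\|D_I^*\|_8\le C\ell^{1/4}$. Hence, by Lemma \ref{L2},
\[
\|\Delta_I\|_4\le C\sqrt\ell\Big(2^{-j/8}+\sum_{i\le j}2^{(i-j)/2}x_i^3\Big).
\]
Apply Lemma \ref{L3} to each generation in \eqref{tel}. Since $\sum_{k\ge0}\min(p2^{-k/2},\sqrt p)\le C\sqrt p\log p$, we obtain
\begin{equation}\label{R4}
\|\cR_I\|_p\le C\sqrt{p\ell}\,\Big(\log p+\sum_{i\le j}x_i^3\Big).
\end{equation}
With $p=12$, \eqref{J}--\eqref{R4} give $jx_j\le C\sqrt j+C\sum_{i\le j}x_i^3$. By Lemma \ref{L8}, $x_i\to0$, and therefore
\[
\sqrt j\,x_j\le C+o(1)\max_{i\le j}\sqrt i\,x_i .
\]
Thus $x_j\le Cj^{-1/2}$ and $\sum x_i^3<\infty$. The first claim now follows from \eqref{Lin} and \eqref{R4}. Together with \eqref{J} it gives the second claim for $Z(I)$, and chaining gives it for $D(I)$.\fin

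\section{Proof of the limit theorems}
\subsection{A sharper comparison}
Let $d\in\{3,4\}$ and let $\nu$ be regular. In both dimensions the factor $e^{Cb(t)}$ in \eqref{sub} is just too large for our purpose. We improve it by showing that the interaction responsible for it is almost deterministic. We first define a good event $G_t$ and an error $\gamma_t$.

For $d=3$, let $G_t=\{M_{[0,t]}+D^*_{[0,t]}\le t^{0.01}\}$ and $\gamma_t=t^{0.26}$.

For $d=4$, let $n=\lfloor\log_2t\rfloor$ and $\gamma_t=n^{2/3}$. Put $I_0=[0,1]$, $I_j=[2^{j-1},2^j]$ and $y_j=2^{-j/2}D(I_j)+2^{-j/4}M_{I_j}$. Let $G_t$ be the event that $\sum_{j\le n}\sqrt{j+1}\,y_j\le C_2n$ holds both for the path and for its time reversal. By Proposition \ref{P3} and Lemma \ref{L4}, $\Es[e^{c\sqrt{j+1}\,y_j}]\le2$. So $\Es[1_{G_t^c}]\le2^{n+2}e^{-cC_2n}$, and we take $C_2$ large.

In both cases, Proposition \ref{P2} or \eqref{sub} shows that $Q_t(G_t^c)\le t^{-10}$ for large $t$. They also show that, with $Q_{2t}$-probability at least $1/2$, both halves of the path belong to $G_t$.

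\begin{prop}\label{P4}
For large $t$ and every functional $F\ge0$ on $[0,t]$, we have $Q_t[F;G_t]\le e^{C\gamma_t}\Es[F]$. In particular, $Q_t[F;G_t]\le C\|F\|_{\gamma_t}$.
\end{prop}

\pf Concatenate $k+1$ paths from $G_t$, and let $I=[0,kt]$ and $I'=[kt,(k+1)t]$. We claim that, uniformly in $k\ge1$,
\begin{equation}\label{Udet}
U(I,I')=c_0\rho^2\big\{b(t)+b(kt)-b((k+1)t)\big\}+O(\gamma_t).
\end{equation}
The expression in braces is $\int_I\int_{I'}g(\tau)$. Let $E_-(u)$ be the integral of $e^I_--\rho$ over the part of $I$ within distance $u$ of $kt$. Define $E_+(u)$ in the same way with $e^{I'}_+$ and $I'$. In \eqref{U}, replace $p_\tau$ by $c_0g(\tau)$ and then integrate by parts. The error in \eqref{Udet} is at most a constant times
\begin{align*}
1&+\int_I\!\int_{I'}g(\tau)\Big(1\wedge\frac{|Z_{r'}-Z_r|^2}\tau\Big)\\
&+\int_0^\infty\Big\{|E_+(u)|g(u)+|E_-(u)|\big(g(u)-g(u+t)\big)\Big\}du .
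\end{align*}

Let $d=3$. Then $|Z_{r'}-Z_r|\le C\gamma_t(1+\tau/t)$, so the double integral is $O(\gamma_t)$. By \eqref{ebar}, $|E_+(u)|\le Ct^{0.01}(u\wedge t)^{3/4}$ and $|E_-(u)|\le Ct^{0.01}(u^{3/4}+ut^{-1/4})$. So the last integral is also $O(\gamma_t)$.

Let $d=4$. Values of $\tau$ or $u$ below $1$ or above $2^n$ contribute $O(1)$. Put $\tilde y_j=\sum_{i\le j}2^{(i-j)/2}y_i$, where the $y_i$ of the two sides of $kt$ are added together. By \eqref{ebar}, values in $[2^{j-1},2^j]$ contribute at most $C\min(1,\tilde y_j)+C2^{-j/4}$. Since $\sum_j\sqrt{j+1}\,\tilde y_j\le Cn$, splitting the sum at $j=n^{2/3}$ gives a total of $O(n^{2/3})$. This proves \eqref{Udet}.

Now put $\zeta(t)=\log S_t+\lambda t+\nu c_0\rho^2b(t)$. We have $S_t^2/S_{2t}=Q_{2t}[e^{-\nu U([0,t],[t,2t])}]$. So \eqref{Udet} with $k=1$ gives $\zeta(2t)\le2\zeta(t)+C\gamma_t$. Since $\zeta(t)=o(t)$, iteration yields $\zeta(t)\ge-C\gamma_t$. Finally, summing \eqref{Udet} over $k<N$ gives
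\[
\Es[F]^N\ge\br{1,T_t(F1_{G_t})^N1}\ge\big(e^{\zeta(t)-C\gamma_t}Q_t[F;G_t]\big)^Ne^{-Cb(Nt)}.
\]
Take $N$th roots and let $N\to\infty$. The last assertion follows by applying the first to $F^{\gamma_t}$.\fin

\subsection{Proof of Theorem \ref{T1}}
Let $X^t_u=t^{-1/4}Z_{ut}$. By \eqref{mom}, Kolmogorov's criterion applies to the linear interpolation of $Z$ on a grid of mesh $(\log t)^C$, and the interpolation error is $o(t^{1/4})$ in probability. So $(X^t)$ is tight. Moreover $\sup|X^t|$ is bounded in $L^2(Q_t)$.

Let $\varphi$ be piecewise linear with $\varphi_0=0$ and $|\varphi'|\le1$. Define $\cR_I$ and $\Delta_I$ with the function $r\mapsto t\varphi_{r/t}$. On $G_t$, Lemma \ref{L2} gives $|\Delta_I|\le Ct^{0.03}\sqrt{|I|}$. In each generation of \eqref{tel}, only boundedly many intervals contain a break point. On the others $\Delta_I$ is odd, and it remains odd after symmetric truncation at this bound. Lemma \ref{L3} and Proposition \ref{P4} therefore give
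\[
Q_t[|\cR_{[0,t]}|;G_t]\le C_\varphi t^{0.03}\sqrt{\gamma_tt}\,\log t=o(t^{3/4}).
\]
The event $G_t^c$ is negligible, because $|\cR_{[0,t]}|\le Ct^2(1+D([0,t]))$.

Define
\[
\mathsf A_\delta\varphi(u)=\beta\int_{v\in[0,1],\,|v-u|\ge\delta}\frac{\varphi_u-\varphi_v}{|u-v|^{5/2}}\,dv .
\]
Let $\delta(u)$ be the distance from $u$ to the break points and the end points. Then $\mathsf A_\delta\varphi(u)$ is bounded by $C\delta(u)^{-1/2}$ and is constant in $\delta<\delta(u)$. So it converges in $L^1$ to a function $\mathsf A\varphi$, and $\int\psi\cdot\mathsf A\varphi=\cE(\psi,\varphi)$ for $\psi\in H^{3/4}$.

For $f_r=t^{1/4}\varphi_{r/t}$, scaling gives
\[
\xi_f=t^{-1/2}\int\varphi'\cdot dX^t+\int X^t\cdot\mathsf A_{1/t}\varphi+\nu t^{-3/4}\cR_{[0,t]}=\int X^t\cdot\mathsf A\varphi+o(1)
\]
in $L^1(Q_t)$. By Proposition \ref{P1}(iii), $\int X^t\cdot\mathsf A\varphi$ converges to a centered normal law with variance $\cE(\varphi,\varphi)$. This is the law of $\int X\cdot\mathsf A\varphi$.

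A probability measure on a separable Banach space is determined by the laws of a separating linear space of continuous functionals. So it remains to show that a real continuous function $x$ with $\int x\,\mathsf A\varphi=0$ for all piecewise linear $\varphi$ is constant.

Let $x_0\in H^{3/4}$ minimize $\cE$ among functions with the same end values as $x$. Put $y=x-x_0$ and extend it by zero to $\R$. Then $\int y\,\mathsf A\varphi=0$ whenever $\varphi$ vanishes at both ends. Suppose $m=\max y>0$. Let $y_\epsilon\in C^2$ be the convolution of $y$ with a tent function of mass one and width $\epsilon$, and let $u_\epsilon$ be a maximum point of $y_\epsilon$. Along a subsequence $u_\epsilon\to u_0\in(0,1)$, and $y(u_0)=m$. Testing with the tent centered at $u_\epsilon$ gives
\[
0=\int_\R\frac{y_\epsilon(u_\epsilon)-y_\epsilon(v)}{|u_\epsilon-v|^{5/2}}\,dv-\int_{\R\setminus[0,1]}\frac{m\,dv}{|u_0-v|^{5/2}}+o(1).
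\]
By Fatou's lemma, $\int_0^1(m-y(v))|u_0-v|^{-5/2}dv\le0$. This is impossible, since $y(0)=0$. The same argument applies to $-y$, so $x=x_0$.

Finally, let $\varphi$ be affine with the end values of $x$. Then $\cE(x,x-\varphi)=0$ by minimality, and $\cE(x,\varphi)=0$ by assumption. Hence $\cE(x,x)=0$ and $x$ is constant.\fin

\subsection{Proof of Theorem \ref{T2}}
\noindent\emph{Proof of (i).} Put
\[
\Xi_s=Z_s+\nu\int_0^sJ^{[0,t]}(u)du,\qquad\Theta=\sup_{s\le t}|\Xi_s-\beta(\log t)Z_s| .
\]
Then $\xi_f=\int f'\cdot d\Xi$. Let $p\ge4$, and let $I$ be a dyadic subinterval of $[0,t]$ of length $2^{-k}t\ge1$. By \eqref{local}, Proposition \ref{P3} and Lemma \ref{L4}, the increment of $\Xi-\beta(\log t)Z$ over $I$ has $\|\cdot\|_p$-norm at most $C(k+\log p)\sqrt{p|I|}$. Inside an interval of the last generation its oscillation is at most $C(1+D(I))\log t$, since $|J^{[0,t]}|\le C$. Taking the maximum over generation $k$ costs a factor $2^{k/p}$. Summing over $k$, we get $\|\Theta\|_p\le C\sqrt{pt}\log p$.

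Proposition \ref{P4} now gives
\[
Q_t[\Theta;G_t]\le C\sqrt{\gamma_tt}\,\log\gamma_t=o(\sqrt{t\log t}).
\]
By \eqref{sub} with $p=\log t$ we have $Q_t[\Theta^2]\le Ct^2$, so $G_t^c$ is negligible. Thus $X^t_u=\sqrt{(\log t)/t}\,Z_{ut}$ satisfies
\[
Q_t\Big[\sup_u\big|\beta X^t_u-(t\log t)^{-1/2}\,\Xi_{ut}\big|\Big]\to0 .
\]
Proposition \ref{P1}(i) gives $Q_t|\Xi_{s'}-\Xi_s|^4\le C(s'-s)^2(\log t)^2$. Hence $(X^t)$ is tight.

For $f_r=\sqrt{t/\log t}\,\varphi_{r/t}$ with $\varphi$ piecewise linear, we have $\xi_f=\beta\int\varphi'\cdot dX^t+o(1)$ in $L^1(Q_t)$. By Proposition \ref{P1}(iii), $\int\varphi'\cdot dX^t$ converges to a centered normal law with variance $\beta^{-1}\int|\varphi'|^2$. This identifies the limit.\fin

\noindent\emph{Proof of (ii).} Now $b$ is bounded, so $\br{1,T_t1}\ge c$ by \eqref{S}. Hence $T_t1$ converges in $L^2$ to a nonzero $\Psi\ge0$ with $T_s\Psi=\Psi$.

The unweighted chain $(\eta_k)_{k\ge0}$ is mixing, as one checks on Laplace functionals using $\sup p_k\to0$. The kernel of $T_1$ is equivalent to the kernel of this chain. It follows that $\Psi>0$ almost everywhere. It also follows that the chain remains ergodic under the stationary reversible law
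\[
Q[F]=\br{\Psi,T_\ell(F)\Psi}/\|\Psi\|^2 ,
\]
extended in the obvious way to include $\eta$. Since $Q\le\Es$, all moments of $D([0,1])$ are finite.

We use the following theorem of Kipnis and Varadhan \cite{KV}. Let $(\eta_k)$ be a stationary ergodic reversible chain, and let $v\in L^2$ satisfy
\[
Q[v(\eta_0)\phi(\eta_0)]^2\le C\,Q[(\phi(\eta_1)-\phi(\eta_0))^2]\qquad(\phi\in L^2).
\]
Then $\sum_{k<n}v(\eta_k)$ is a martingale plus a remainder. The martingale increments are a fixed square integrable function of $(\eta_k,\eta_{k+1})$, and the maximum of the remainder up to time $n$ is $o(\sqrt n)$ in probability.

Take for $v(\eta)$ a coordinate of $Q[Z_1\mid\eta_0=\eta]$. The condition holds because $Q[Z_1\phi(\eta_0)]=\frac12Q[Z_1(\phi(\eta_0)-\phi(\eta_1))]$ by time reversal. So $Z_n$ is a martingale with stationary ergodic increments, up to a negligible remainder. By the martingale invariance principle and rotation invariance, the rescaled path converges to $\sigma B$ under $Q$ for some $\sigma\ge0$.

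For a functional on $[s,t-s]$ we have $Q_t[F]=\br{T_s1,T_{t-2s}(F)T_s1}/\br{1,T_t1}$. So on this interval $Q_t$ and $Q$ are close in total variation when $s$ is large, uniformly in $t$. The two end pieces are negligible by \eqref{sub} and Lemma \ref{L4}. The convergence therefore holds under $Q_t$, and \eqref{dens} shows that $\sigma>0$.\fin

\subsection{Proof of Theorem \ref{T3}}
Along any sequence $t\to\infty$, we may assume by Skorokhod's representation that $X^t\to X$ uniformly almost surely. Then $t^{-1/4}\cW_t^K$ lies in a shrinking neighborhood of the compact set $X([0,1])$. This gives the upper bound.

For the lower bound, let $\chi=1_K/|K|$, $k=\chi*\chi(-\cdot)$ and
\[
L^t(x)=t^{-1/4}\int_0^t\chi(t^{1/4}x-Z_r)\,dr .
\]
This probability density vanishes outside $t^{-1/4}\cW^K_t$. Write $v=t^{1/4}y$ and $\delta Z=Z_{r'}-Z_r$. By \eqref{shift} and \eqref{dens},
\begin{align*}
Q_t\int|L^t(x+y)-L^t(x)|^2dx&=t^{-5/4}\iint_{[0,t]^2}Q_t[2k(\delta Z)-k(\delta Z+v)-k(\delta Z-v)]\\
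&\le Ct^{-1/4}+C\int_0^1u^{-3/4}(1\wedge|y|^2u^{-1/2})\,du\\
&\le C(t^{-1/4}+|y|),
\end{align*}
where $C$ now also depends on $K$. So $L^t$ is uniformly close in $L^2$ to its mollifications, and these converge because $X^t\to X$. Therefore $L^t$ converges in $L^2(\R^3)$, in probability, to the occupation density $L$ of $X$. It follows that the volume of $\{L>0\}\setminus t^{-1/4}\cW_t^K$ tends to zero in probability.

It remains to show that $L>0$ almost everywhere on $X([0,1])$. From now on $D(I)$ refers to $X$. For a dyadic interval $I\subset[0,1]$, let $L_I$ be the occupation density of $X$ on $I$. Fix a large $N$ and call $I$ \emph{thin} if $\int L_I^2>N|I|^{5/4}$. If $I$ is not thin, the Cauchy--Schwarz inequality gives $|\{L_I>0\}|\ge|I|^{3/4}/N$.

A tent of height one and half-width $w$ has energy at most $Cw^{-1/2}$ in \eqref{form}. Let $u,v\in I$ and $w=|u-v|\wedge\dist(u,\partial I)$. Given $X$ outside $I$, the coordinates of $X_u-X_v$ are therefore independent Gaussians with variance at least $cw^{1/2}$. Integrating the density bound $Cw^{-3/4}$ shows that $I$ is thin with conditional probability at most $C/N$.

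Fix nested dyadic intervals $[0,1]=I_0\supset\dots\supset I_n$ with $|I_j|=2^{-j}$, and put $I_j'=I_{j-1}\setminus I_j$. The probability that at least $n/4$ of the $I'_j$ are thin is at most $2^n(C/N)^{n/4}$.

Next let $\Sigma^2=\sum_{j=1}^n2^{j/2}D(I_{j-1})^2$. Its mean is at most $Cn$. On the Cameron--Martin space we have $\Sigma^2\le C\cE$, by Morrey's inequality on each of the disjoint intervals $I'_1,\dots,I'_n,I_n$ and Young's convolution inequality. By Gaussian concentration, $\Sigma^2>Nn$ has probability at most $e^{-cNn}$.

For $N$ large, both probabilities are below $4^{-n}$. By the Borel--Cantelli lemma, the following holds almost surely for all large $n$ and all $2^n$ chains: for at least $n/2$ indices $j\le n$, the interval $I'_j$ is not thin and $D(I_{j-1})\le2\sqrt N\,2^{-j/4}$. Thus $\{L>0\}$ has positive upper density at every point of $X([0,1])$. Lebesgue's density theorem completes the proof.\fin

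\end{document}
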